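\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\te}{\widetilde{\eta}}
\newcommand{\wh}{\widehat}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\operatorname{Hom}}
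\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Localization for Quiver Varieties]{Beilinson--Bernstein Localization for Quiver Varieties of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be any finite quiver. Twisted equivariant $\D$-modules on a space of framed representations of $Q$ have two natural quotient categories, given by restriction to the semistable Kirwan--Ness stratum and by quantum Hamiltonian reduction. For every dimension vector and all sufficiently large framings, we determine exactly the generic stability conditions and complex twists for which the two coincide. This proves the abelian localization conjecture of Bezrukavnikov and Losev for such framings. For the standard stability condition we give a sufficient criterion for all framings, which is also necessary as soon as $w>2v$.
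\end{abstract}

\maketitle

\section{Introduction}
Let a reductive group $G$ act on a vector space $R$. The Morse decomposition of McGerty and Nevins \cite{MN3} glues the category of twisted $G$-equivariant $\D$-modules on $R$ from the modules with unstable microsupport and a microlocal category that quantizes the semistable quotient of $T^*R$. The microlocal category is useful in representation theory when it is the module category of the quantum Hamiltonian reduction of $\D(R)$. For flag varieties, Beilinson and Bernstein \cite{BB} found the twists for which this happens.

In this paper we find them for Nakajima quiver varieties of arbitrary type, provided the framing is large.

\subsection{Quantized Quiver Varieties}
Let $Q$ be a finite quiver with vertex set $I$; loops and multiple arrows are allowed. Fix $I$-graded vector spaces $V,W$ of dimensions $v,w$, with all $v_i>0$, and put
\[
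R=\Rep(Q,v)\oplus\Hom_I(V,W),\qquad G=\prod_i\GL(V_i).
\]
Points of $T^*R$ are written $(x,y,\sj,\si)$, with $\sj:V\to W$ and $\si:W\to V$, and $\mu$ is the moment map. Let $Q_\infty$ be obtained by adding a vertex $\infty$ and $w_i$ arrows from $i$ to $\infty$. Write $\alpha_i$ for its coordinate vectors and $(\ ,\ )$ for its symmetrized Euler form, and set $\bv=v+\alpha_\infty$. Thus $R=\Rep(Q_\infty,\bv)$.

A character $\theta\in\Z^I$ of $G$ is \emph{generic} if $\theta\cdot\alpha\neq0$ for all positive roots $\alpha\leq v$, and \emph{positive} if all $\theta_i>0$. For generic $\theta$, the group $G$ acts freely on $\mu^{-1}(0)^{ss}$, and the quotient $X$ is the Nakajima quiver variety.

Let $\Phi:\fg\to\D(R)$ be the symmetrized quantum comoment map, that is, the infinitesimal action on $\C[R]$ plus half the trace on $R^*$. Let $\lambda\in\C^I$. A \emph{$\lambda$-twisted module} is a finitely generated $\D(R)$-module $M$ on which $\Phi-\lambda$ integrates to a rational $G$-action. We write $M_\lambda$ for the subspace on which $\Phi=\lambda$. The functor $M\mapsto M_\lambda$ is represented by the projective object
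\[
\cQ_\lambda=\D(R)/\D(R)(\Phi-\lambda)(\fg).
\]
It is a quotient functor onto the finitely generated modules over the quantum Hamiltonian reduction $A_\lambda=(\cQ_\lambda)_\lambda$.

Call $M$ \emph{unstable} if $SS(M)$ contains no $\theta$-semistable point. The quotient by the unstable modules is the category of coherent modules over a quantization $\D_\lambda$ of $X$, and the quotient functor $j^*$ takes $\cQ_\lambda$ to $\D_\lambda$; see \cite[Section~2]{BL}. One says that \emph{abelian localization holds} if the global sections functor is an equivalence from this category to the finitely generated $\Gamma(\D_\lambda)$-modules.

\subsection{Localization}
For a positive root $\alpha$ of $Q$ and an integer $\ell$, define
\[
\sigma_\lambda(\alpha,\ell)=\lambda\cdot\alpha+\tfrac12(\alpha,\bv-\ell\alpha).
\]

\begin{thm}\label{main}
For every $Q$ and $v$ there is a constant $C$ with the following property. Suppose $w_i\geq C$ for all $i$. Then, for every generic $\theta$ and every $\lambda\in\C^I$, the following are equivalent.
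\begin{enumerate}
\item Abelian localization holds.
\item A $\lambda$-twisted module $M$ is unstable if and only if $M_\lambda=0$.
\item For all positive roots $\alpha$ and all $\ell\geq1$ with $\ell\alpha\leq v$,
\[
\sigma_{\pm\lambda}(\alpha,\ell)\notin\Z_{<0},
\]
where the sign is that of $\theta\cdot\alpha$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{gldim}
Let $w$ be sufficiently large. Then $A_\lambda$ has finite global dimension unless $\sigma_\lambda(\alpha,\ell)$ and $\sigma_{-\lambda}(\alpha,\ell)$ are both negative integers for some $(\alpha,\ell)$ as in (3). The excluded parameters form a finite union of hyperplanes.
\end{corollary}

For the standard stability condition we can treat all framings. Recall that $X\neq\emptyset$ if and only if $\bv$ is a root of $Q_\infty$ \cite{CB1}.

\begin{thm}\label{positive}
Let $\theta$ be positive and let $X\neq\emptyset$. Suppose that:
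\begin{enumerate}
\item[(a)] for every positive real root $\alpha\leq v$, one has $\sigma_\lambda(\alpha,\ell)\notin\Z_{<0}$ for $\ell=0$ and for each $\ell\geq1$ such that $\bv-\ell\alpha$ is a root;
\item[(b)] for every positive imaginary root $\alpha\leq v$, one has $\sigma_\lambda(\alpha,1)\notin\Z_{<0}$.
\end{enumerate}
Then assertions (1) and (2) of Theorem \ref{main} hold. Moreover, for positive $\theta$, assertions (1), (2) and (3) are equivalent whenever $w_i>2v_i$ for all $i$.
\end{thm}

For the quiver that produces the cotangent bundle of the full flag variety of $\GL_n$, condition (a) reads $\lambda\cdot\alpha\notin\Z_{\leq0}$, which is the condition of \cite{BB}. For the Jordan quiver, (b) says that $k(\lambda-w/2)\notin\Z_{<0}$ for $1\leq k\leq v$. This is the known condition for Hilbert schemes and Gieseker spaces \cite{GS,KR,L2}.

\subsection{Methods}
A slice argument reduces the theorems to simple modules with finite $G$-multiplicities. We decompose the character of such a module in a Morse-theoretic fashion and find that the only indecomposable pieces come from real roots of an auxiliary quiver. The character is therefore a matrix coefficient of vertex operators. For positive $\theta$, irreducibility of integrable Kac--Moody modules then produces a $G$-type below $\lambda$, and global generation of the tautological bundles moves it up to $\lambda$. For general $\theta$, a large framing splits the module into two unframed factors. A second slice argument, at a wall in the space of stability conditions, reduces each factor to the positive case.

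\subsection{Antecedents and Further Directions}
Abelian localization holds at $\lambda+k\theta$ for $k\gg0$ by \cite{BPW}. McGerty and Nevins related derived localization to finite global dimension in \cite{MN1}. In \cite{MN2} they used the Kirwan--Ness stratification to give a sufficient condition for one half of (2), the vanishing of $M_\lambda$ for unstable $M$.

The exact locus was conjectured by Bezrukavnikov and Losev \cite{BL}; see also \cite[Section~1.3]{L3}. The closest earlier result is Losev's proof of the conjecture in finite and affine type $A$ \cite{L3}. That proof uses a torus action with finitely many fixed points, which general quiver varieties lack.

Several of our tools are borrowed. The slices are those of \cite{L1,BL}. The role of real roots is suggested by the counting conjecture of \cite{BL}. The decomposition of characters is modeled on work of Paradan \cite{P} and De Concini--Procesi--Vergne \cite{DPV}, and uses a form of Lusztig's restriction functor. The dimension count in Lemma \ref{both} follows \cite{CB3}. Lattice vertex algebras also arise in Joyce's approach to the homology of quiver moduli; see \cite{LM}.

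We do not prove the conjecture for small framings, and for general $\theta$ we do not compute the constant $C$.

\subsection*{Conventions}
Inequalities between vectors are componentwise; $w>2v$ means $w_i>2v_i$ for all $i$. We put $q(d)=\frac12(d,d)$ and $p(d)=1-q(d)$. Singular supports refer to the Bernstein filtration unless stated otherwise. The pair $(\D(R),\Phi)$ does not depend on the orientation of $Q_\infty$, so the automorphism $g\mapsto{}^tg^{-1}$ gives a symmetry $(\lambda,\theta)\mapsto(-\lambda,-\theta)$ of all our statements.

\section{Roots, Types, and Slices}
This section reduces questions about arbitrary modules to questions about modules with finite multiplicities.

\subsection{Roots}
We use roots of quivers with loops in the sense of Kac; see \cite{K1,CB1}. The positive roots are the dimension vectors of indecomposable representations. In particular, adding or deleting loops at a vertex where $d_i=1$ does not affect whether $d$ is a root. The dimension vector of a stable module over the preprojective algebra is a root \cite{CB1,BS}.

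\begin{lemma}\label{rootmap}
Let $\beta_1,\dots,\beta_r$ be positive roots of a quiver, with $(\beta_k,\beta_l)\leq0$ for $k\neq l$. Let $\wh Q$ have $r$ vertices, $-(\beta_k,\beta_l)$ edges between $k$ and $l$, and $p(\beta_k)$ loops at $k$. Then the isometry $a\mapsto\sum a_k\beta_k$ takes positive roots of $\wh Q$ to positive roots.
\end{lemma}
\begin{proof}
Simple reflections of $\wh Q$ correspond to reflections in real roots. So we may assume that $a$ lies in the fundamental region, and that it has full support. Put $\alpha=\sum a_k\beta_k$. If $(\alpha,\alpha_i)>0$, then no $\beta_k$ equals $\alpha_i$, because $(\alpha,\beta_k)\leq0$. The reflection at $i$ therefore keeps every $\beta_k$ positive and lowers $\alpha$. After finitely many steps $(\alpha,\alpha_i)\leq0$ for all $i$. The support of $\alpha$ is connected, since $\wh Q$ and the supports of the $\beta_k$ are. Thus $\alpha$ lies in the fundamental region.
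\end{proof}

Extend $\lambda$ to the vertex $\infty$ by requiring $\lambda\cdot\bv=0$, and put
\[
\eta=\lambda+\tfrac12(\bv,-),\qquad h_\lambda(u)=\lambda\cdot u-\tfrac12(u,\bv-u).
\]
Then $\sigma_\lambda(\alpha,\ell)=\eta\cdot\alpha-\ell q(\alpha)$. An \emph{integral root} is a positive root $\alpha$ with $\eta\cdot\alpha\in\Z$. This notion is the same for $\lambda$, for $-\lambda$, and for their translates by $\Z^I$. We will use one more condition:
\begin{enumerate}
\item[(c)] $h_\lambda(u)>0$ for every nonempty sum $u\leq v$ of integral roots such that $\bv-u$ is a root.
\end{enumerate}

\begin{lemma}\label{abc}
If $\bv$ is a root, then (a) and (b) imply (c).
\end{lemma}
\begin{proof}
Put $\bv_0=\bv-u$. Write $u=\sum\gamma_k$ as a sum of as few integral roots as possible. By Lemma \ref{rootmap}, $(\gamma_k,\gamma_l)\geq0$ for $k\neq l$. We have
\[
h_\lambda(u)=\sum_kh_\lambda(\gamma_k)+\sum_{k<l}(\gamma_k,\gamma_l).
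\]
If $\gamma_k$ is real and $\ell=(\gamma_k,\bv)$, then $\bv-\ell\gamma_k$ is a root. So (a) gives $h_\lambda(\gamma_k)=\sigma_\lambda(\gamma_k,\ell)+1\geq1$; for $\ell<0$ use $\sigma_\lambda(\gamma_k,\ell)>\sigma_\lambda(\gamma_k,0)$. If $\gamma_k$ is imaginary, (b) gives
\[
h_\lambda(\gamma_k)\geq-(\gamma_k,\bv-\gamma_k)=-(\gamma_k,\bv_0)-\sum_{l\neq k}(\gamma_k,\gamma_l).
\]
The Weyl group of $Q$ moves an imaginary $\gamma_k$ into the fundamental region, while keeping $\bv_0$ and all positive imaginary roots positive. Hence $(\gamma_k,\bv_0)\leq0$, and distinct imaginary summands are orthogonal.

Adding up, we get $h_\lambda(u)\geq0$. Equality forces all $\gamma_k$ to be imaginary, with $(\gamma_1,\bv-\gamma_1)=0$. In that case move $\gamma_1$ into the fundamental region. Then $\bv-\gamma_1\geq0$ vanishes at every vertex outside the support of $\gamma_1$ that is adjacent to this support. So the root $\bv$ has disconnected support, which is absurd.
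\end{proof}

\subsection{Types}
Through $\Phi$, a $\lambda$-twisted module $M$ is a sum of finite-dimensional simple $\fg$-modules $V_\chi$. Write $m_M(\chi)$ for the multiplicities. We call $\chi$ a \emph{type} of $M$ if $m_M(\chi)\neq0$. For $\lambda'\in\lambda+\Z^I$, we write $\chi\leq\lambda'$ if $V_\chi^*\otimes\det^{\lambda'}$ is a polynomial representation of $G$.

Let $\theta$ be generic. For a $G$-stable good filtration, $\gr M$ descends to a coherent sheaf on $X$, and $\theta$ defines an ample line bundle. By Serre's theorem, for $k\gg0$,
\begin{equation}\label{serre}
\lambda+k\theta\text{ is a type of }M\iff M\text{ is not unstable}.
\end{equation}
In particular the Bernstein and order filtrations give the same unstable modules.

\begin{lemma}\label{propagate}
Let $S$ be a simple module and $\chi$ a type of $S$.
\begin{enumerate}
\item For a character $\psi$ of $G$, we have $m_S(\chi+\psi)\geq\dim\C[SS(S)]_\psi$.
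\item If $\theta$ is positive, $S$ is not unstable, and $\chi\leq\lambda$, then $\lambda$ is a type of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $S$ the filtration generated by one copy of $V_\chi$. Then $\gr S$ is a quotient of $\C[T^*R]\otimes V_\chi$, with support $SS(S)$. A semi-invariant that kills the generators vanishes on $SS(S)$. This proves (1).

For positive $\theta$, a point is semistable exactly when $\ker\sj$ contains no nonzero subrepresentation. At such a point, the composites of paths with the coordinates of $\sj$ span each $V_i^*$. Their products are covariants which span the dual of any polynomial representation. Hence $(\gr S)_\lambda$ generates $\gr S$ at every semistable point, and (2) follows.
\end{proof}

\subsection{Slices}\label{sec:slices}
For the moment let $R$ be any representation of $G$. Let $z\in\mu^{-1}(0)$ have closed orbit and connected stabilizer $H$, and let $T^*\wh R$ be the symplectic normal space to the orbit. Write $\wh\lambda$ for the restriction of $\lambda$ to $\on{Lie}(H)$.

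We use the quantum slice theorem of \cite[Section~6]{L1}, in the form used in \cite[Sections~3--4]{BL}. Complete the Rees modules of the $\cQ_\lambda$ along $Gz$, and those of the modules $\wh\cQ_{\wh\lambda}$ for $(H,\wh R)$ at the origin. Then for $\lambda'-\lambda\in\Z^I$ there are $\C[\![\hbar]\!]$-linear isomorphisms
\begin{equation}\label{slicethm}
\Hom\big(\cQ^\wedge_{\lambda,\hbar},\cQ^\wedge_{\lambda',\hbar}\big)\cong
\Hom\big(\wh\cQ^\wedge_{\wh\lambda,\hbar},\wh\cQ^\wedge_{\wh\lambda',\hbar}\big),
\end{equation}
compatible with composition. Here the morphisms are the equivariant ones, given by semi-invariants of weight $\lambda-\lambda'$. No shift of parameter occurs, since $\Phi$ is symmetrized.

\begin{lemma}\label{slice}
Let $M$ be a quotient of $\cQ_{\lambda'}$ with no type in a set $\Xi\subseteq\lambda'+\Z^I$. If $z\in SS(M)$, then $\wh\cQ_{\wh\lambda'}$ has a nonzero quotient with no type in $\wh\Xi$.
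\end{lemma}
\begin{proof}
Otherwise $\wh\cQ_{\wh\lambda'}$ is a quotient, hence a summand, of a finite sum of modules $\wh\cQ_{\wh\lambda}$ with $\lambda\in\Xi$. By \eqref{slicethm}, some $\hbar^n$, viewed as an endomorphism of $\cQ^\wedge_{\lambda',\hbar}$, factors through a sum of the $\cQ^\wedge_{\lambda,\hbar}$. These have no nonzero maps to the completed Rees module $M_\hbar^\wedge$, so $\hbar^n$ kills $M^\wedge_\hbar$. But $M^\wedge_\hbar$ has no $\hbar$-torsion, and it is nonzero because $z\in SS(M)$.
\end{proof}

In the quiver case, $z$ is a semisimple module over the preprojective algebra of $Q_\infty$, and the normal space is $\Ext^1(z,z)$ \cite{CB3}. The simple summands give a decomposition
\[
\bv=\bv_0+\sum_k\wh v_k\beta_k
\]
into roots with pairwise nonpositive products, where $\bv_0$ involves $\alpha_\infty$. Up to a trivial summand, $\wh R$ is the framed representation space for the quiver $\wh Q$ attached to the $\beta_k$, with dimension $\wh v$ and framing $\wh w_k=-(\beta_k,\bv_0)$.

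We call the data attached to any such decomposition a \emph{slice}. By Lemma \ref{rootmap}, roots of $\wh Q$ map to roots of $Q$, and roots $\wh\bv-u$ of $\wh Q_\infty$ with $u\leq\wh v$ map to roots of $Q_\infty$. In particular a slice of a slice is a slice. The numbers $q$, $\sigma$ and $h$ are preserved. Hence \emph{conditions (a), (b), (c) and (3) pass to slices}, with $\theta$ replaced by its restriction.

Write $R=R^G\oplus\Rb$, where $\Rb$ consists of the representations in which all loops have trace zero. A twisted $\D(\Rb)$-module is \emph{admissible} if its multiplicities are finite. Equivalently, its singular support lies in the null cone.

\begin{corollary}\label{reduce}
Suppose some module has the type $\lambda'$ and no type in $\Xi$. Then on some slice there is a simple admissible module with the type $\wh\lambda'$ and no type in $\wh\Xi$.
\end{corollary}
\begin{proof}
The largest quotient of $\cQ_{\lambda'}$ with no type in $\Xi$ is nonzero, and has the form $\D(R^G)\boxtimes K$. If $K$ is admissible, take a simple quotient of $K$. Otherwise $SS(K)$ contains a nonzero closed orbit. Its stabilizer is smaller than $G$, so we conclude by Lemma \ref{slice} and induction on $\dim G$.
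\end{proof}

\section{Characters of Admissible Modules}
In this section we show that the character of an admissible module is built from real roots.

We work with all nonzero dimension vectors $d\leq\bv$ of $Q_\infty$. Let $\Rb_d$ be the space of representations with traceless loops, acted on by $G_d=\prod\GL_{d_i}$. Admissible modules on $\Rb_d$ are defined as before, and Lemma \ref{propagate}(1) applies to them. The scalars in $G_d$ act trivially, so the entries of any type sum to zero. For $d=\bv$ we recover the previous setting. Let $g(d)$ be the number of loops at vertices in the support of $d$. Then
\begin{equation}\label{dimcount}
\dim\Rb_d-\dim G_d+1=p(d)-g(d).
\end{equation}

\subsection{Growth and Semistability}
\begin{lemma}\label{growth}
Let $N$ be an admissible module on $\Rb_d$.
\begin{enumerate}
\item $N$ is holonomic, and $\sum_{|\chi|\leq t}m_N(\chi)\dim V_\chi=O(t^{\dim\Rb_d})$.
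\item The types of $N$ lie within bounded distance of a closed cone $\mathcal C$ such that $SS(N)$ has a $\theta$-semistable point for every character $\theta\in\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Hilbert--Mumford criterion, $SS(N)$ is covered by finitely many sets $G_d\cdot(E\cap\mu^{-1}(0))$, with $E$ the positive weight space of a cocharacter. These sets are isotropic, so $N$ is holonomic.

The highest weight vectors of $\gr N$ form a finitely generated module over the algebra of highest weight vectors in $\C[T^*\Rb_d]$. Choose homogeneous weight vectors $f_1,\dots,f_s$ generating this algebra. Call a subset of the $f_i$ \emph{good} if its product does not vanish identically on $SS(N)$. The product of any other subset acts nilpotently. So the module is spanned by monomials in good subsets, applied to finitely many vectors.

Let $\mathcal C$ be the union of the cones spanned by the weights of good subsets. A monomial whose weight is a character is a semi-invariant, which gives (2). No nonconstant monomial in a good subset has weight zero, since $SS(N)$ lies in the null cone. Hence the type $\chi$ occurs only in degrees $O(1+|\chi|)$, and the estimate follows from holonomicity.
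\end{proof}

\begin{lemma}\label{both}
Let $N$ be simple and admissible on $\Rb_d$. Let $\theta$ be a character such that, for $0\leq u\leq d$, we have $\theta\cdot u=0$ exactly when $u$ is proportional to $d$. Suppose $SS(N)$ contains both a $\theta$-semistable and a $(-\theta)$-semistable point. Then $p(d)\leq g(d)$, and if equality holds then $d$ is a root.
\end{lemma}
\begin{proof}
Fix a type $\chi$. By Lemma \ref{propagate}(1), $\chi-k\theta$ is a type for all sufficiently divisible $k$. The same lemma then gives $\dim\C[SS(N)]_{k\theta}\leq m_N(\chi)$. So only finitely many stable factors occur in the $\theta$-semistable preprojective modules in $SS(N)$. These modules form a stack of dimension $\dim\Rb_d-\dim G_d=-q(d)-g(d)$.

Stratify this stack by the socle layers in the category of semistable modules. Let the layers have dimension vectors $u_1,\dots,u_r$, and let $n_a$ be the vector of multiplicities of the stable factors in the $a$th layer. Recall from \cite[Lemma~1]{CB2} that
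\[
\dim\Ext^1(Y,Y')=\dim\Hom(Y,Y')+\dim\Hom(Y',Y)-(\dim Y,\dim Y').
\]
Building a module one layer at a time, we see that a stratum has dimension at most
\[
\sum_a\Big(-n_a\cdot n_a+n_a\cdot n_{a+1}-\sum_{b>a}(u_a,u_b)\Big)\leq-1-q(d)+\sum_aq(u_a).
\]
So $\sum q(u_a)\geq1-g(d)$ for some stratum.

All the $u_a$ are proportional to $d$. If $q(d)\geq0$, then $q(d)\geq\sum q(u_a)\geq1-g(d)$. Suppose $q(d)<0$. Adding scalars to the loops shows that a stable factor $Y$ has $2p(\dim Y)=\dim\Ext^1(Y,Y)\geq2g(d)$. So each $q(u_a)$ is negative and at most $1-g(d)$. This forces $r=1$, and again $q(d)\geq1-g(d)$.

Finally, $d$ is proportional to the root $\dim Y$. If that root is imaginary, $d$ is a root. If it is real and $p(d)=g(d)\geq0$, then $d=\dim Y$.
\end{proof}

\subsection{An Auxiliary Quiver}
Put $\alpha_i'=v_i\alpha_i$ if $i$ carries a loop, and $\alpha_i'=\alpha_i$ otherwise, including $i=\infty$. Let $L$ be the lattice with basis $\alpha_i'$. Let $Q'$ be a quiver \emph{without loops} having $-(\alpha_i',\alpha_j')$ edges between distinct vertices $i,j$. We identify its root lattice with $L$, and write $(\ ,\ )'$ and $q'$ for its forms. If $d\in L$ and $0\leq d\leq\bv$, then $d$ has coefficient $0$ or $1$ at each vertex with a loop.

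\begin{lemma}\label{aux}
Let $d\in L$ be nonzero, with $0\leq d\leq\bv$.
\begin{enumerate}
\item If $d$ is a root of $Q'$, then it is a root of $Q_\infty$.
\item If $d$ is a root of $Q_\infty$ and $p(d)=g(d)$, then it is a real root of $Q'$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), add $p(\alpha_i')$ loops at each vertex $i$ of $Q'$ and apply Lemma \ref{rootmap}.

For (2), delete from $Q_\infty$ the loops at vertices with $v_i=1$. Then $d$ remains a root with $p(d)=g(d)$, and the simple reflections of the new quiver are simple reflections of $Q'$. If now $g(d)=0$, then $d$ is real and we are done. Otherwise move $d$ into the fundamental region. This does not change the entries $d_i\geq2$ at the vertices of its support that have $g_i\geq1$ loops. If the support has more than one vertex, then
\[
p(d)-1=-\tfrac12\sum_id_i(d,\alpha_i)\geq\sum_{g_i\geq1,\ d_i>0}\big((g_i-1)d_i^2+\tfrac12d_i\big)\geq g(d),
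\]
a contradiction. So $d$ has become some $\alpha_i'$.
\end{proof}

\subsection{Restriction}
A \emph{row} of color $i$ is a pair $(i,r)$ with $1\leq r\leq\bv_i$. A set $A$ of rows has a dimension vector $d_A$, and indexes the coordinates $z_a$ on the diagonal torus of $G_{d_A}$. Writing $i(a)$ for the color of $a$, put
\[
\Gamma_A=\Big\{\xi\in\C^A\ \Big|\ \sum\xi_a=0,\quad\xi_a\in\eta_{i(a)}+\tfrac12(\alpha_{i(a)},d_A)+\Z\Big\}.
\]
This set is nonempty exactly when $\eta\cdot d_A\in\Z$. For $d_A\in L$, an \emph{admissible module on $A$} is an admissible module on $\Rb_{d_A}$ whose types lie in $\Gamma_A$. When $A$ consists of all rows, these are the admissible $\lambda$-twisted modules.

We identify functions on $\Gamma_A$ with formal series in the monomials $z^\xi$. For distinct rows $a,b$, put
\[
[ab]=(z_a/z_b)^{1/2}-(z_b/z_a)^{1/2},\qquad c_{ab}=(\alpha_{i(a)},\alpha_{i(b)}),\qquad e_{ab}=2\delta_{i(a)i(b)}-c_{ab}\geq0.
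\]
Let $\mathsf d$ be the Weyl denominator, the product of the $[ab]$ over pairs of the same color. For an admissible module $N$ on $A$, define
\[
D_N=\mathsf d\cdot\sum_\chi m_N(\chi)\big(\mathsf d\cdot\on{ch}V_\chi\big).
\]
By Weyl's formula, this is a well-defined function on $\Gamma_A$.

For a set partition $\pi$ of $A$, let $\nabla_\pi$ be the product of the $[ab]^{e_{ab}}$ over pairs in different blocks. Let $\Delta_\pi$ be the product of the $[ab]^2$ over pairs of the same color in different blocks. The signs of these products will not matter.

\begin{lemma}\label{restrict}
Let $\pi=\{A',A''\}$. If $d_{A'}\notin L$, then $\nabla_\pi D_N=0$. Otherwise $\nabla_\pi D_N$ is a finite sum of terms $\pm\Delta_\pi D_{N'}D_{N''}$, with $N',N''$ admissible on $A',A''$.
\end{lemma}
\begin{proof}
Consider the cocharacter with weight $1$ on $A'$ and $0$ on $A''$. Its weights on $\fg_{d_A}$ and on the linear generators of the Weyl algebra $\D$ are $0,\pm1$. Let $\fn$ and $\fw$ be the respective subspaces of weight $1$. Then $\fn\oplus\fw$ acts on $N$ by commuting operators.

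The Koszul homology groups $H_k=H_k(\fw,N)$ are holonomic over the Weyl algebra on the weight zero generators, by Bernstein's theorem on direct and inverse images. The Levi subalgebra acts on them through its own symmetrized comoment map plus half its trace on $\fw$. The algebra $\fn$ acts by zero, since $\Phi(\fn)\subseteq\fw\D$. So there is a spectral sequence
\[
\Lambda^j\fn\otimes H_k\Longrightarrow H_{j+k}(\fn\oplus\fw,N).
\]
By Kostant's theorem, $H_*(\fn,N)$ has finite multiplicities for the Levi, and therefore so does the abutment. Induction on $k$ shows that each $H_k$ has finite multiplicities. Computing the Euler characteristic of the abutment in both ways gives
\[
\nabla_\pi D_N=\pm\Delta_\pi\sum_k(-1)^kD_{H_k},
\]
where $D_{H_k}$ is formed using the symmetrized comoment map of the Levi.

If $\pi$ separates two rows at a vertex with a loop, the Levi fixes a nonzero vector of $\Rb_{d_A}$. A nontrivial Weyl algebra then acts on the finite-dimensional multiplicity spaces of $H_k$, so $H_k=0$.

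Otherwise the weight zero subspace is $\Rb_{d_{A'}}\oplus\Rb_{d_{A''}}$. A simple subquotient of $H_k$ is determined by a nonzero multiplicity space. This is a finite-dimensional simple module over the endomorphism algebra of the projective object representing that multiplicity space. The algebra is a tensor product, so the subquotient has the form $N'\boxtimes N''$.
\end{proof}

\subsection{Decomposition of Characters}
Let $\mathcal R$ be the set of positive real roots $\beta\leq\bv$ of $Q'$ with $\eta\cdot\beta\in\Z$. For a set $B$ of rows, let $\delta_B$ be the constant function $1$ on $\Gamma_B$. To an ordered partition $A=B_1\sqcup\dots\sqcup B_r$ with all $d_{B_k}\in\mathcal R$, attach the \emph{monomial}
\begin{equation}\label{monomial}
\prod_k\delta_{B_k}\cdot\prod_{k<l}\ \prod_{a\in B_k,\,b\in B_l}[ab]^{c_{ab}},
\end{equation}
where each factor is expanded in ascending powers of $z_a/z_b$. Let $\cA(A)$ be the span of the monomials.

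\begin{prop}\label{decompose}
If $N$ is admissible on $A$, then $D_N\in\cA(A)$.
\end{prop}
\begin{proof}
We use induction on $|A|$ and may assume that $N$ is simple. By iterating Lemma \ref{restrict}, we see that $F=D_N$ satisfies
\begin{equation}\label{closed}
\nabla_\pi F\in\Delta_\pi\bigotimes_{B\in\pi}\cA(B)\qquad\text{whenever }|\pi|\geq2.
\end{equation}
Every monomial also satisfies \eqref{closed}. This is clear if $\pi$ splits no block $B_k$. If $\pi$ splits $B_k$, then connectedness of the support of a root gives a factor $[ab]$ of $\nabla_\pi$ with $a,b\in B_k$, and this factor kills $\delta_{B_k}$.

\emph{Step 1.} Fix a real vector $\xi$ with distinct entries and sum zero, such that no proper nonempty subset of the entries has sum zero. Say that a function \emph{vanishes toward $\xi$} if it vanishes outside a bounded set in some open cone around $\xi$. We claim that $D_N=F_0+F_1$, where $F_0$ is a polynomial function on $\Gamma_A$, and $F_1\in\cA(A)$ vanishes toward $\xi$.

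Suppose $F$ satisfies \eqref{closed} and is killed by all $\nabla_\pi$ with $|\pi|>k$, where $k\geq2$. For each $\pi$ with $k$ blocks, order the blocks so that $\xi$ has negative sum on the first. Expand $\nabla_\pi^{-1}$ in this order, as in \eqref{monomial}, and put
\[
F_\pi=\nabla_\pi^{-1}\cdot(\nabla_\pi F).
\]
By \eqref{closed}, $F_\pi$ is defined and belongs to $\cA(A)$. On its support, the sum over the first block is bounded below, so $F_\pi$ vanishes toward $\xi$.

If $\pi'\neq\pi$ has at least $k$ blocks, it splits a block of $\pi$. Then $\nabla_{\pi'}\nabla_\pi$ is divisible by some $\nabla_{\pi''}$ with $|\pi''|>k$, whence $\nabla_{\pi'}F_\pi=0$. Thus $F-\sum_\pi F_\pi$ satisfies \eqref{closed} and is killed by all $\nabla_{\pi'}$ with $|\pi'|\geq k$.

Starting from $D_N$ and $k=|A|$, we arrive at a function $F_0$ killed by all $\nabla_\pi$ with $|\pi|=2$. At a common zero of these Laurent polynomials, all the $z_a$ are equal. So the translations of $\Gamma_A$ act unipotently on $F_0$, and $F_0$ is a polynomial. This proves the claim.

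\emph{Step 2.} If $F_0\neq0$, then $\deg F_0\leq p(d_A)-g(d_A)$.

Choose a smooth function $\varphi$ with compact support near $\xi$, whose integral against the leading term of $F_0$ is nonzero. Then $\sum_xD_N(x)\varphi(\on{Re}x/t)$ grows like $t^{\deg F_0+|A|-1}$. On the other hand, $\mathsf d$ is a product of $n$ difference operators, where $\dim G_{d_A}=|A|+2n$. Also $\dim V_\chi$ is comparable to $t^n$ in the region concerned. Summation by parts and Lemma \ref{growth}(1) bound the sum by
\[
O\Big(t^{-2n}\sum_{|\chi|=O(t)}m_N(\chi)\dim V_\chi\Big)=O\big(t^{\dim\Rb_{d_A}-2n}\big).
\]
Now use \eqref{dimcount}.

\emph{Step 3.} Choose $\theta$ as in Lemma \ref{both}. Suppose $SS(N)$ has no semistable point for one of $\pm\theta$, and take $\xi$ close to that vector. By Lemma \ref{growth}(2), $D_N$ vanishes toward $\xi$, so $F_0=0$. In the remaining case, Lemma \ref{both} and Step 2 show that $F_0$ is a multiple of $\delta_A$, and that it is zero unless $d_A$ is a root with $p(d_A)=g(d_A)$. For such a root, $d_A\in\mathcal R$ by Lemma \ref{aux}, so $\delta_A$ is a monomial.
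\end{proof}

\section{Vertex Operators}
In this section we rewrite Proposition \ref{decompose} in a lattice vertex algebra and draw two consequences. Throughout, $S$ is an admissible $\lambda$-twisted module. For the standard facts about vertex operators, see \cite{Bo,FLM}.

\subsection{The Vertex Algebra}
Give $\mathfrak h=L_\C\oplus L_\C^*$ the nondegenerate form that extends $(\ ,\ )'$ and the natural pairing, and vanishes on $L_\C^*$. Define $\te\in L_\C^*$ by
\[
\te\cdot\alpha_i'=\eta\cdot\alpha_i'+p(\alpha_i').
\]
For $u\in L$ with $0\leq u\leq\bv$, one checks directly that
\begin{equation}\label{weights}
q'(u)-\te\cdot u=q(u)-\eta\cdot u=h_{-\lambda}(u)=h_\lambda(\bv-u).
\end{equation}

Let $\cV$ be the vertex algebra built from the Heisenberg algebra of $\mathfrak h$ and the even lattice $\{\beta\in L\mid\eta\cdot\beta\in\Z\}$. It is a sum of Fock spaces with vacuum vectors $e^\beta$. Let $\cF_\lambda$ be its module with vacuum vectors $e^{\beta-\te}$. The conformal weight of $e^{\beta-\te}$ is $q'(\beta)-\te\cdot\beta$. Write $|\lambda\rangle=e^{-\te}$. The same algebra $\cV$, with the same cocycle, acts on $\cF_{\lambda'}$ for every $\lambda'\in\lambda+\Z^I$.

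For $\beta\in\mathcal R$, put $E_\beta=\on{Res}_tY(e^\beta,t)$. This operator preserves conformal weights. With the analogous operator for $-\beta$, it generates a locally finite action of $\mathfrak{sl}_2$. For $\phi\in\cV$ we abbreviate $Y(\phi,1)$ to $Y(\phi)$; it maps $\cF_\lambda$ to its completion with respect to conformal weight. We have
\begin{equation}\label{commute}
[E_\beta,Y(\phi)]=Y(E_\beta\phi).
\end{equation}

Let $\Pi$ be the set of $\beta\in\mathcal R$ such that $(\gamma,\beta)'\leq0$ for all $\gamma\in\mathcal R$ smaller than $\beta$. Distinct elements of $\Pi$ have nonpositive product. Indeed, otherwise their difference would be a root, so they would be comparable. Write $\Pi=\Pi_0\sqcup\Pi_1$ according to the coefficient of $\alpha_\infty$.

The operators attached to $\Pi_0$ give an integrable action of the derived Kac--Moody algebra with Cartan matrix $(\beta,\beta')'$. Let $\mathfrak a$ be its positive part, which is generated by the $E_\beta$. Put
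\[
U=U(\mathfrak a),\qquad\cV_1=\sum_{\beta\in\Pi_1}Ue^\beta.
\]
For $\beta\in\Pi_1$, the module $Ue^\beta$ is a quotient of the part of degree one in $\beta$ of the Kac--Moody algebra on $\Pi_0\cup\{\beta\}$. So Lemmas \ref{rootmap} and \ref{aux} give:
\begin{equation}\label{degrees}
\text{every degree $\leq\bv$ occurring in $\mathfrak a$ or in $\cV_1$ is an integral root of $Q_\infty$.}
\end{equation}

\begin{prop}\label{formula}
There is a finite sum $\sB=\sum u''Y(\phi)u'$ of total degree $\bv$, with homogeneous $u',u''\in U$ and $\phi\in\cV_1$, such that for every $\lambda'\in\lambda+\Z^I$:
\begin{enumerate}
\item $m_S(\lambda')$ is the coefficient of the vacuum vector in $\sB|\lambda'\rangle$;
\item if $S$ has no type $\chi\leq\lambda'$, then $\sB|\lambda'\rangle=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f$ be a polynomial in the $z_a/z_\infty$, symmetric in each color. Consider the constant term of $D_S\,z^{-\lambda}f$. When $f$ runs over products of Schur polynomials, we obtain the multiplicities $m_S(\chi)$ with $\chi\leq\lambda$, up to one nonzero factor. The case $f=1$ gives $m_S(\lambda)$.

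Now replace $D_S$ by a monomial \eqref{monomial}. Put $\beta_k=d_{B_k}$, and let $B_s$ contain the row $\infty$. The factor $\delta_{B_k}$ has the effect of setting $z_a=t_k$ for $a\in B_k$, and by homogeneity we may put $t_s=1$. By \eqref{weights}, $q(\beta_k)-\eta\cdot\beta_k=1-\te\cdot\beta_k$. So the constant term equals
\[
\pm\on{Res}\ f\cdot\prod_{k<l}(t_l-t_k)^{(\beta_k,\beta_l)}\prod_{k\neq s}t_k^{-\te\cdot\beta_k}\,dt_k,
\]
expanded for $|t_1|\ll\dots\ll|t_r|$. Distinct blocks share no vertex with a loop, so $(\beta_k,\beta_l)=(\beta_k,\beta_l)'$.

By the product formula for vertex operators, the vector
\begin{equation}\label{word}
E_{\beta_r}\cdots E_{\beta_{s+1}}Y(e^{\beta_s})E_{\beta_{s-1}}\cdots E_{\beta_1}|\lambda\rangle
\end{equation}
is, up to sign, the same residue with $f$ replaced by
\[
\exp\Big(\sum_{n>0}\sum_k\frac{t_k^n}{n}\beta_k(-n)\Big)e^{\bv-\te}.
\]
The coefficients of this exponential are multiples of products of power sums in the variables of each color, and its vacuum coefficient is $1$. None of the signs changes when $\lambda$ is replaced by $\lambda'$. By Proposition \ref{decompose}, a linear combination of the operators in \eqref{word} therefore has properties (1) and (2).

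It remains to express these operators through $\Pi$. Let $\beta\in\mathcal R\smallsetminus\Pi$. Choose a minimal $\gamma\in\mathcal R$ smaller than $\beta$ with $c=(\gamma,\beta)'>0$. We claim that $\beta'=\beta-c\gamma$ is positive. This is clear if $c=1$. If $c\geq2$, then $\beta-\gamma$ is a positive imaginary root, and hence so is its reflection $\beta-(c-1)\gamma$. If $\beta'$ were negative, then $-\beta'\in\mathcal R$ would be smaller than $\gamma$, with $(-\beta',\beta)'=c^2-2>0$. This contradicts minimality.

So $\beta'\in\mathcal R$. By $\mathfrak{sl}_2$-theory and conformal weights, $E_\gamma^ce^{\beta'}$ is a nonzero multiple of $e^\beta$. If $\gamma$ involves $\alpha_\infty$, then $c=1$, and we use $E_{\beta'}e^\gamma$ instead. Induction on $\beta$ and \eqref{commute} finish the proof.
\end{proof}

\subsection{Polynomiality}
Let $\theta$ be generic. Call a root $\alpha$ \emph{$\theta$-positive} or \emph{$\theta$-negative} according to the sign of $\theta\cdot\alpha$. By \eqref{commute}, \eqref{degrees} and the PBW theorem, we can reorder $\sB$ as
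\begin{equation}\label{reorder}
\sB=Y(\gamma)+\sum u_+Y(\phi)u_-.
\end{equation}
Here $\gamma,\phi\in\cV_1$ are homogeneous. The factor $u_+$ (respectively $u_-$) is a product of elements of $\mathfrak a$ whose degrees are $\theta$-positive (respectively $\theta$-negative) integral roots. In each term of the sum, at least one of these products is nonempty.

Let $\sP(\lambda')$ be the vacuum coefficient of $Y(\gamma)|\lambda'\rangle$. The vector $\gamma$ has degree $\bv$ and conformal weight $1$. Hence $\sP$ is a polynomial of degree at most $1-q'(\bv)$.

\begin{prop}\label{polynomial}
Let $\lambda'\in\lambda+\Z^I$. Then $m_S(\lambda')=\sP(\lambda')$ in each of the following cases:
\begin{enumerate}
\item $\theta$ is positive and $\lambda'$ satisfies (c);
\item $w>2v$, and $\lambda'\cdot\alpha$ has the sign of $\theta\cdot\alpha$ for every integral root $\alpha\leq v$.
\end{enumerate}
\end{prop}
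\begin{proof}
By \eqref{weights}, the initial and final vacuum vectors both have conformal weight zero, and $u_\pm$ preserve conformal weights. So a term of the sum in \eqref{reorder} has zero vacuum coefficient if $h_{\lambda'}(\deg u_+)>0$ or $h_{-\lambda'}(\deg u_-)>0$.

In case (1) we have $u_-=1$, and $\bv-\deg u_+=\deg\phi$ is a root by \eqref{degrees}. In case (2) it is enough to note that
\begin{equation}\label{negative}
(u,\bv-u)\leq2u\cdot(v-u)-w\cdot u<0
\end{equation}
for all nonzero $u$ with $0\leq u\leq v$.
\end{proof}

\subsection{Existence of Low Types}
\begin{prop}\label{low}
Let $\theta$ be positive and let $\lambda$ satisfy (a) and (b). If $\sP\neq0$, then $S$ has a type $\chi\leq\lambda$.
\end{prop}
\begin{proof}
Let $\beta\in\Pi_0$ and put $\ell_\beta=\te\cdot\beta+1$. If $\beta$ involves no vertex with a loop, it is a real root of $Q$, and $\ell_\beta=\sigma_\lambda(\beta,0)+1\geq1$. Otherwise it is an imaginary root of $Q$, and $\ell_\beta=\sigma_\lambda(\beta,1)+2\geq2$ by \eqref{weights}. Thus $|\lambda\rangle$ generates an integrable lowest weight module. By the irreducibility of such modules \cite[Corollary~10.4 and \S9.10]{K2},
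\begin{equation}\label{presentation}
U|\lambda\rangle\cong U\Big/\sum_{\beta\in\Pi_0}UE_\beta^{\ell_\beta}.
\end{equation}

Consider the map $\Psi(\phi\otimes\psi)=Y(\phi)\psi$ on $\cV\otimes\cF_\lambda$. It is $U$-linear by \eqref{commute}. We claim that it is injective. For $k\in\mathfrak h$ and a polynomial $f=\sum f_nt^n$, write $k[f]=\sum f_nk(n)$. Then
\[
k[f]\,Y(\phi)\psi=Y\big(k[f(1+t)]\phi\big)\psi+Y(\phi)\,k[f]\psi.
\]
The jets of $f$ at $0$ and at $1$ can be prescribed independently. So $\ker\Psi$ is stable under $k(n)\otimes1$ and $1\otimes k(n)$ for all $n\geq0$. If it were nonzero, it would contain a tensor product of two vacuum vectors. But $\Psi$ does not vanish on such a product. This proves the claim.

Suppose $S$ has no type $\chi\leq\lambda$. By Proposition \ref{formula} and the claim,
\[
\sum u''\cdot\big(\phi\otimes u'|\lambda\rangle\big)=0\qquad\text{in }\cV_1\otimes U|\lambda\rangle.
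\]
Let $\iota$ be the antipode of $U$. By \eqref{presentation}, the rule $\phi\otimes u|\lambda\rangle\mapsto\iota(u)\phi$ defines a map to $\cV_1/\sum_\beta E_\beta^{\ell_\beta}\cV_1$. This map kills the image of $\mathfrak a$. It sends the displayed element to the sum of the vectors $u''\iota(u')\phi$ over the terms in which $u''$ is a scalar. By \eqref{commute}, that sum is $\gamma$. Hence
\[
\gamma\in\sum_{\beta\in\Pi_0}E_\beta^{\ell_\beta}\cV_1.
\]
Since $\gamma\neq0$, \eqref{degrees} shows that $\bv-\ell_\beta\beta$ is a positive root for some $\beta\in\Pi_0$. This $\beta$ involves no vertex with a loop, for otherwise $\ell_\beta\geq2$ and $\ell_\beta\beta\not\leq v$. So $\beta$ is real and $\sigma_\lambda(\beta,\ell_\beta)=-1$, contrary to (a).
\end{proof}

\section{Positive Stability Conditions}
We can now prove both halves of assertion (2) for positive $\theta$. In the next statement $X$ may be empty.

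\begin{prop}\label{halves}
Let $\theta$ be positive and let $M$ be a $\lambda$-twisted module.
\begin{enumerate}
\item If $\lambda$ satisfies (c) and $M$ is unstable, then $M_\lambda=0$.
\item If $\lambda$ satisfies (a) and (b) and $M$ is not unstable, then $M_\lambda\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose (1) fails. By \eqref{serre} and Corollary \ref{reduce}, after passing to a slice there is an admissible $S$ with the type $\lambda$ and with no type $\lambda+k\theta$ for $k\gg0$. Condition (c) holds at $\lambda+k\theta$ for all $k\geq0$. By Proposition \ref{polynomial}, $m_S(\lambda+k\theta)$ is a polynomial in $k\geq0$. This is a contradiction.

Suppose (2) fails. Choose $k$ so large that $\lambda'=\lambda+k\theta$ satisfies (c) and is a type of $M$. After passing to a slice, there is a simple admissible $S$ with the type $\lambda'$ but not the type $\lambda$. By Proposition \ref{polynomial}, $\sP(\lambda')\neq0$. So $\lambda'+k'\theta$ is a type for $k'\gg0$, and $S$ is not unstable. Proposition \ref{low} gives a type $\chi\leq\lambda$. By Lemma \ref{propagate}(2), $\lambda$ is then a type, a contradiction.
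\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Assertion (2) follows from Lemma \ref{abc} and Proposition \ref{halves}.

For any generic $\theta$, (2) implies (1). Indeed, (2) says that $j^*$ and $M\mapsto M_\lambda$ are quotient functors with the same kernel. The resulting equivalence takes $\D_\lambda$ to $A_\lambda$. So it is the functor of global sections, and $\Gamma(\D_\lambda)=A_\lambda$.

Finally let $w>2v$. Then $X\neq\emptyset$, and (3) implies (a) and (b). The implication (1)$\Rightarrow$(3) is Proposition \ref{necessary} below.
\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{Strategy of Proof}
We have just seen that (2) implies (1). We prove that (1) implies (3) by constructing a module with $M_\lambda=0$. For (3)$\Rightarrow$(2), the difficulty is that the degree of $\sP$ grows with $w$. We first show that, for $w>2v$, the question whether $\lambda$ is a type of a simple admissible module depends only on two unframed modules. Each of these can then be studied with a framing that does not depend on $w$.

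\subsection{Removing the Framing}
\begin{prop}\label{split}
Let $w>2v$, and let $S$ be simple, admissible and $\lambda$-twisted. Then there are a decomposition $v=v'+v''$ and simple admissible modules $N',N''$ on $\Rb_{v'},\Rb_{v''}$ with the following property. An element $\lambda'\in\lambda+\Z^I$ is a type of $S$ if and only if $N'$ and $N''$ have types $\chi'$ and $\chi''$ with
\[
\chi'\leq\lambda'+\tfrac12(\bv-v',-),\qquad\chi''\geq\lambda'-\tfrac12(\bv-v'',-).
\]
\end{prop}
\begin{proof}
\emph{Step 1: the open stratum of the support.} The Lie algebra $\bigoplus\mathfrak{gl}(W_i)$ acts on $S$ through its symmetrized comoment map, and preserves the finite-dimensional $G$-isotypic components. So $S$ is equivariant for $\on{SL}(W)=\prod\on{SL}(W_i)$.

Stratify $\Rb$ by $\dim\ker\sj$. Let $v''$ be a minimal value on the support of $S$, let $Z$ be the corresponding stratum, and let $\mathcal U$ be the open set where $\dim\ker\sj\leq v''$. Fix $V''\subseteq V$ of dimension $v''$, with stabilizer $P$ and quotient $V'$. Then
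\[
Z=G\times_P\big(\Rb_v\times\on{Inj}(V',W)\big),
\]
where $\on{Inj}$ denotes the space of injective graded maps. The normal bundle of $Z$ is $\cN=\Hom_I(V'',W/\sj V)$.

The group $\on{SL}(W)$ acts transitively on $\on{Inj}(V',W)$ with connected stabilizers. By Kashiwara's equivalence, $S|_{\mathcal U}$ is therefore the direct image of the module on $Z$ induced from $\cM\boxtimes\mathcal O$, for a simple twisted $P$-equivariant $\D(\Rb_v)$-module $\cM$. It has a filtration whose graded pieces are obtained by tensoring that module with $\Sym^k\cN\otimes\det\cN$.

\emph{Step 2: sections.} Apply the Borel--Weil--Bott theorem on the Grassmannians of $v_i'$-planes in $W_i$. Since $w_i-v_i\geq2$, the bundles $\Sym^k\cN$ have no $H^1$ on $\on{Inj}(V',W)$. Their sections are
\[
\bigoplus_{\nu',\ |\nu''|=k}\mathbb S^{\nu'}V'\otimes\mathbb S^{\nu''}V''^*\otimes W_{\nu',\nu''}.
\]
Here $\nu',\nu''$ are tuples of partitions with at most $v_i'$ and $v_i''$ rows, $\mathbb S$ denotes a Schur functor, and $W_{\nu',\nu''}$ has highest weight $(\nu''_1,\nu''_2,\dots,0,\dots,-\nu'_2,-\nu'_1)$ at each vertex.

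Different values of $k$ involve different representations $W_{\nu',\nu''}$, so the connecting maps for the filtration vanish. Therefore
\begin{equation}\label{sections}
\Gamma(\mathcal U,S)\cong\bigoplus_{\nu',\nu''}\on{Ind}_P^G\big(\cM\otimes\mathbb S^{\nu'}V'\otimes\mathbb S^{\nu''}V''^*\otimes\kappa\big)\otimes W_{\nu',\nu''}\otimes(\det W)^{v''-v/2}.
\end{equation}
The weight $\kappa=(\det V')^{w/2-v''}(\det V'')^{v'-w/2}$ and the power of $\det W$ account for $\det\cN$ and for the symmetrization. Induction is taken after twisting by $\det^{-\lambda}$, so as to have rational representations.

In every $\mathfrak{gl}(W_i)$-highest weight in \eqref{sections}, the entry in position $v_i+1$ is $v_i''-v_i/2$. This entry determines the stratum. Now $S$ embeds in $\Gamma(\mathcal U,S)$, and the quotient is an $\on{SL}(W)$-equivariant module supported on other strata. If the quotient were nonzero, the same computation on an open stratum of its support would produce a highest weight with a different such entry at some vertex. Hence $S=\Gamma(\mathcal U,S)$.

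\emph{Step 3: the module $\cM$.} In this step we use the order filtration. Every $(x,y)\in SS(\cM)$ extends to a point $(x,y,\sj,\si)\in SS(S)$ with $\ker\sj=V''$. We may add to $\si$ any conormal vector $W/\sj V\to V''$. The matrix entries of $\sj\cdot(\text{path})\cdot\si$ are $G$-invariants of positive order, so they vanish on $SS(S)$ by admissibility. It follows that $x$ and $y$ preserve $V''$.

Let $\fw$ be the span of the generators of $\D(\Rb_v)$ whose symbols express this condition. The grading of $\cM$ by a cocharacter defining $P$ is then bounded on one side, and $\fw$ acts locally nilpotently. By Kashiwara's lemma,
\[
\cM=N\otimes\Sym\fw^*,
\]
where $N$ is the joint kernel of $\fw$. It is a simple module over the Weyl algebra on the weight zero generators. The representation $\fw^*$ is a sum of spaces $V_i'\otimes V_j''^*$. The nilradical of $\on{Lie}(P)$ kills $N$, and the Levi acts on $N$ by its symmetrized comoment map plus half the trace on $\fw^*$.

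For suitable large $\nu',\nu''$, each multiplicity space of $N$ embeds, by \eqref{sections}, in a multiplicity space of $S$. So $N$ has finite multiplicities. As in Lemma \ref{restrict}, we get $N=N'\boxtimes N''$.

By Frobenius reciprocity, $\lambda'$ is a type of $S$ exactly when one of the inducing representations in \eqref{sections} has a $P$-semi-invariant of weight $\lambda'$. The factor $\Sym\fw^*\otimes\mathbb S^{\nu'}V'\otimes\mathbb S^{\nu''}V''^*$ is polynomial in $V'$ and $V''^*$. The weight $\kappa+\frac12\on{tr}_{\fw^*}$ equals $-\frac12(\bv-v',-)$ on $V'$ and $\frac12(\bv-v'',-)$ on $V''$. So such a semi-invariant gives types $\chi',\chi''$ as stated. Conversely, such types give a semi-invariant in $N\otimes\mathbb S^{\nu'}V'\otimes\mathbb S^{\nu''}V''^*\otimes\kappa$.
\end{proof}

\subsection{A Fixed Framing}
\begin{prop}\label{deep}
Fix $Q$ and $v$, and let $w_i=2v_i+1$. There is a constant $C_1$ with the following property. Let $\theta$ be generic, and suppose that every integral root $\alpha\leq v$ satisfies
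\[
\begin{cases}
\sigma_\lambda(\alpha,\ell)\geq0\ \text{ for all $\ell\geq1$ with $\ell\alpha\leq v$},&\text{if }\theta\cdot\alpha>0,\\
\eta\cdot\alpha\leq-C_1,&\text{if }\theta\cdot\alpha<0.
\end{cases}
\]
If a simple admissible module has the type $\lambda+k\theta$ for some $k\geq0$, then it has the type $\lambda$.
\end{prop}
\begin{proof}
Suppose there is a sequence of counterexamples $(\theta_n,\lambda_n,S_n)$ with $C_1=n$. Pass to a subsequence along which the set of integral roots $\alpha\leq v$ and the signs of the $\theta_n\cdot\alpha$ are constant, and each $\lambda_n\cdot\alpha$ is constant or tends to $\pm\infty$. By \eqref{negative}, $\lambda_n\cdot\alpha>0$ for the $\theta_n$-positive integral roots. For the others, $\lambda_n\cdot\alpha\to-\infty$.

There is a $\xi\in\Z^I$ that vanishes on the integral roots with $\lambda_n\cdot\alpha$ constant, and has the sign of the limit on the rest. Indeed, the real vector $\on{Re}(\lambda_n-\lambda_1)$ has this property for $n\gg0$, and the conditions are rational. Choose $e\geq1$ such that the semi-invariants of weight $e\xi$ have no common $\xi$-semistable zero. Put $r=|1-q'(\bv)|$.

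Fix $n$ so large that, for all $j\geq-re$, the vector $\lambda_n+j\xi$ has the signs of $\theta_n$ on the integral roots. Drop the index $n$, and let $\lambda'=\lambda+k\theta$ be the given type of $S$. By Proposition \ref{polynomial}(2), $m_S$ agrees with $\sP$ at $\lambda+j\xi$ and $\lambda'+j\xi$ for all $j\geq-re$. Since $\sP(\lambda')\neq0$, the weight $\lambda'+j\xi$ is a type for $j\gg0$. By Lemma \ref{growth}(2), $SS(S)$ contains a $\xi$-semistable point, hence a $\xi$-polystable point $z$.

We claim that the polynomial $j\mapsto\sP(\lambda+j\xi)$ is not zero. Suppose it is. Add to $\Rb$ a line whose coordinate $t$ has weight $-\xi$, and consider $M=S\boxtimes\C[t]$. This module is a quotient of $\cQ_{\lambda'-\xi/2}$, and
\[
M_{\lambda-\xi/2}=\bigoplus_{j\geq0}S_{\lambda+j\xi}=0.
\]
The point $(z,\,t=1,\,\partial_t=0)$ lies in $SS(M)$ and has closed orbit \cite{King}. Its stabilizer is that of $z$, and its symplectic normal space is $\Ext^1(z,z)$ up to trivial summands. So the stable summands of $z$ define a slice in the sense of Section \ref{sec:slices}. By Lemma \ref{slice}, this slice carries a module $\wh M$ with the type $\wh\lambda'$ but not the type $\wh\lambda$.

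The roots of the slice are orthogonal to $\xi$. Its integral roots $\leq\wh v$ therefore map to $\theta$-positive integral roots. Hence $\wh\lambda$ satisfies (a) and (b), and $\wh\lambda'$ satisfies (c) by \eqref{negative}. Give the slice a \emph{positive} stability condition. By Proposition \ref{halves}(1) at $\wh\lambda'$, the module $\wh M$ is not unstable. By Proposition \ref{halves}(2) it then has the type $\wh\lambda$. This contradiction proves the claim.

The polynomial has degree at most $r$, so $\lambda-je\xi$ is a type of $S$ for some $0\leq j\leq r$. Some semi-invariant of weight $je\xi$ is nonzero at $z$. By Lemma \ref{propagate}(1), $\lambda$ is a type of $S$. Thus $S$ was not a counterexample.
\end{proof}

\subsection{Proof that (3) Implies (2)}
For fixed $Q$ and $v$, only finitely many pairs $(\wh Q,\wh v)$ occur in slices. Their framings satisfy $\wh w_k=w\cdot\beta_k+O(1)$, with a bound independent of $w$. Condition (3) passes to slices. By \eqref{serre} and Corollary \ref{reduce}, it therefore suffices to prove the following for a simple admissible $S$, when $w$ is large and (3) holds:
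\begin{enumerate}
\item[(i)] if $\lambda$ is a type, then $\lambda+k\theta$ is a type for $k\gg0$;
\item[(ii)] if $\lambda+k\theta$ is a type for some $k\geq0$, then $\lambda$ is a type.
\end{enumerate}

Assume $w>2v$. By (3) and \eqref{negative}, $\lambda\cdot\alpha$ has the sign of $\theta\cdot\alpha$ for every integral root $\alpha\leq v$. So $m_S(\lambda+k\theta)$ is a polynomial in $k\geq0$, by Proposition \ref{polynomial}(2). This proves (i).

For (ii), take $N'$ and $N''$ as in Proposition \ref{split}. Let $W'$ have dimension $w_i'=2v_i'+1$, discarding the vertices with $v_i'=0$. Put
\[
S'=N'\boxtimes\C[\Hom_I(V',W')],\qquad\lambda^\circ=\lambda+\tfrac12(\bv-v',-)+\tfrac12w'.
\]
The module $S'$ is simple and admissible. By Cauchy's formula, it has the type $\lambda^\circ+k\theta$ if and only if $N'$ has a type $\chi'\leq\lambda+k\theta+\frac12(\bv-v',-)$.

The vector $\eta$ attached to $(v',w',\lambda^\circ)$ agrees, on the support of $v'$, with the one attached to $(v,w,\lambda)$. So the numbers $\sigma(\alpha,\ell)$ agree as well. For a $\theta$-negative integral root, (3) gives
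\[
\eta\cdot\alpha\leq(\alpha,\bv)-q(\alpha)=-w\cdot\alpha+O(1).
\]
Thus Proposition \ref{deep} applies to $S'$ once $w$ exceeds a bound depending only on $Q$ and $v$. We conclude that $N'$ has a type $\chi'\leq\lambda+\frac12(\bv-v',-)$.

The symmetry $(\lambda,\theta)\mapsto(-\lambda,-\theta)$ shows in the same way that $N''$ has a type $\chi''\geq\lambda-\frac12(\bv-v'',-)$. By Proposition \ref{split}, $\lambda$ is a type of $S$. \hfill\qedsymbol

\subsection{Proof that (1) Implies (3)}
\begin{prop}\label{necessary}
If $w>2v$ and $\theta$ is generic, then abelian localization implies (3).
\end{prop}
\begin{proof}
Suppose (3) fails. By symmetry we may assume that $\theta\cdot\alpha>0$ and $\sigma_\lambda(\alpha,\ell)\in\Z_{<0}$. Put $u=\ell\alpha$.

\emph{Step 1: a module.} Reverse the framing arrows, so that $R=\Rep(Q,v)\oplus\Hom_I(W,V)$. Fix an indecomposable representation $E$ of $Q$ of dimension $\alpha$. Fix a decomposition $V=V_0\oplus V_1$ with $\dim V_1=u$, and a surjection $\si_0:W\to V_0$ with kernel $K$. Note that $\dim K\geq v$.

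Let $Y_0$ be the affine space of pairs $(x,\si_0)$ such that $x$ vanishes on $V_0$ and induces $E^{\oplus\ell}$ on $V/V_0$. Then $Y=G\cdot Y_0$ is smooth and locally closed in $R$, and
\[
Y=G\times_HY_0,\qquad H=\on{Aut}(E^{\oplus\ell})\ltimes\Hom_I(V_1,V_0).
\]
The group $H$ is connected with reductive quotient $\GL_\ell$. The character $\lambda-\frac12\on{tr}_{R^*}$ is congruent to $\eta$ modulo $\Z^I$, and $\eta\cdot\alpha\in\Z$. So this character integrates to $H$, and $Y$ carries a twisted equivariant flat line bundle $\mathcal L$.

Let $M$ be the zeroth direct image of $\mathcal L$ on $R$. It is a holonomic $\lambda$-twisted module. With $\cN$ the normal bundle of $Y$, it has a filtration whose graded pieces embed in
\[
\Gamma(Y,\mathcal L\otimes\Sym^k\cN\otimes\det\cN),
\]
with equality for $k=0$.

\emph{Step 2: $M_\lambda=0$.} Consider the cocharacter of $H$ that scales $V_1$. It has nonnegative weights on $\C[Y_0]$ and on the fiber of $\cN$ at its fixed point in $Y_0$. Let $n_+$ and $n_-$ be the dimensions of its weight spaces in $R$ of weights $1$ and $-1$. Its weight on $\det\cN$ is $n_+-u\cdot(v-u)$, and the symmetrization adds $\frac12(n_--n_+)$. The total is $-\frac12(u,\bv-u)$.

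A nonzero semi-invariant section on $Y$ is nonzero on $Y_0$. So $M_\lambda\neq0$ would imply
\[
\ell\,\sigma_\lambda(\alpha,\ell)=\lambda\cdot u+\tfrac12(u,\bv-u)\geq0,
\]
which is false.

\emph{Step 3: $M$ is not unstable.} Write a positive multiple $n\theta$ as $\theta'+\psi$, with $\theta'\cdot\alpha=0$ and $\psi\in\Z_{>0}^I$. The character $\theta'$ is trivial on $H$, so $Y$ has an invertible function of weight $\theta'$. The lowest piece of $M$ is nonzero, because $Y$ is quasi-affine. Hence there is a $\chi$ such that $\chi+k\theta'$ is a type of $M$ for all $k$.

Since $\si|_K=0$ on $Y$, the module $M$ has a tensor factor $\Sym(\bigoplus V_i\otimes K_i^*)$, up to a twist. This factor contains every irreducible polynomial representation. So any character in $\lambda+\Z^I$ lying above a type of $M$ is itself a type. In particular $\lambda+kn\theta$ is a type for $k\gg0$. We conclude that $M$ has a simple subquotient $S$ that is not unstable and has $S_\lambda=0$.

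\emph{Step 4: localization fails.} Consider the locus in $\mu^{-1}(0)$ where $\dim\ker\sj=a$. The equation $\mu=0$ prescribes $\si\sj$ in terms of $(x,y)$. Counting first $(x,y)$, then $\sj$, then $\si$, we find that this locus has dimension at most
\[
\dim T^*R-\dim G-a\cdot(w-2v+a).
\]
The same holds for the cokernel of $\si$. So $\mu^{-1}(0)$ is a complete intersection, and outside codimension two $\sj$ is injective and $\si$ is surjective. Such points are stable for every $\theta$. Thus every semi-invariant on $\mu^{-1}(0)^{ss}$ extends to $\mu^{-1}(0)$. Passing to associated graded spaces, we deduce that
\[
\Hom(\cQ_\lambda,\cQ_{\lambda'})\longrightarrow\Hom(j^*\cQ_\lambda,j^*\cQ_{\lambda'})
\]
is surjective for all $\lambda'\in\lambda+\Z^I$.

Choose a type $\lambda'=\lambda+k\theta$ of $S$. If abelian localization held, $j^*\cQ_\lambda$ would be a generator. There would then be a map $\cQ_\lambda^{\oplus r}\to\cQ_{\lambda'}$ with unstable cokernel. Since $S_\lambda=0$, the module $S$ would be a quotient of this cokernel, a contradiction.
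\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{positive}.

\begin{proof}[Proof of Corollary \ref{gldim}]
Take $w$ so large that Theorem \ref{main} applies and $(\alpha,\bv-\ell\alpha)<0$ for all the pairs $(\alpha,\ell)$ in (3). Suppose $\lambda$ is not excluded, and let $\alpha\leq v$ be an integral root. For each $\ell$, one of the integers $\sigma_{\pm\lambda}(\alpha,\ell)$ is nonnegative. So $\lambda\cdot\alpha\neq0$, and the sign in question is that of $\lambda\cdot\alpha$.

Choose a generic $\theta$ that has the same signs as $\on{Re}\lambda$ on the integral roots $\alpha\leq v$. Then (3) holds. So the finitely generated $A_\lambda$-modules are the coherent modules over a quantization of the smooth variety $X$, and $A_\lambda$ has finite global dimension; see \cite{MN1} or \cite[Section~1.3]{L3}.
\end{proof}

\end{document}
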